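\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Tor}{\operatorname{Tor}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\begin{document}

\title[Intersections of quadrics]{Intersections of quadrics: torsion orders of exponential size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torsion order of a complex Fano complete intersection of $r$ quadrics divides $2^r$. We show that for a very general such intersection, of dimension at most a fixed multiple of $r$, it does grow exponentially with $r$. The proof specializes zero-cycles to an affine scheme on which a Milnor symbol detects a point of large order.
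\end{abstract}

\maketitle

\section*{Introduction}

Let $X\subset\PP^{n+r}_\C$ be a smooth complete intersection of $r$ quadrics. Suppose that $n\ge r$, so that $X$ is Fano. Some positive multiple of the diagonal of $X$ then has a Chow decomposition. The least such multiple is the torsion order $\Tor(X)$. It is a stable birational invariant, it equals $1$ if $X$ is retract rational, and it divides the degree of every dominant rational map $\PP^n\dashrightarrow X$. By an argument of Roitman, the torsion order of a Fano complete intersection of multidegree $(d_1,\dots,d_r)$ divides $d_1!\cdots d_r!$ (see \cite[Proposition 5.2]{CL}). In our case it divides $2^r$.

Chatzistamatiou and Levine \cite{CL} took up the question of how far this bound is from the truth. For the generic intersection of quadrics, over the function field of the parameter space, it is attained. The reason is that all closed points have large degree, and this says nothing over an algebraically closed field.

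Over $\C$, lower bounds come from the specialization method of Voisin \cite{V} and Colliot-Th\'el\`ene and Pirutka \cite{CTP}. They were obtained in \cite{CL}, then by Schreieder \cite{S2} and Lange and Schreieder \cite{LS} for hypersurfaces, and by Lange and Zhang \cite{LZ} and Liang and Xu \cite{LX} for complete intersections. The prime powers produced there do not exceed the largest degree of an equation. For quadrics one gets at best a factor $2$, however many equations there are. Very general intersections of quadrics are stably irrational for $(n,r)=(4,3)$ by Hassett, Pirutka and Tschinkel \cite{HPT}, and for $r\ge3$ and $3\le n\le r+1$ by Nicaise and Ottem \cite{NO}. We know of no published example with torsion order divisible by $4$. The recent theorems of Hotchkiss \cite{H} and of B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} hold in all dimensions, but concern equations of degree at least four.

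We prove that for very general $X$
\[
\Bigl\lfloor 2^{-42}\,r\,(r/n)^8\Bigr\rfloor\ \le\ \log_2\Tor(X)\ \le\ r
\]
(Theorem \ref{main}). Thus $\log_2\Tor(X)$ has the order of magnitude of $r$ as long as $n/r$ stays bounded, and it tends to infinity as long as $n=o(r^{9/8})$. For small Fano index the constant is better: in index one, $\Tor(X)$ is divisible by $2^{\lfloor r/240\rfloor}$. We do not determine the exact value of $\Tor(X)$.

In \S\ref{sec1} we reduce the problem to an inequality for points with values in valued fields. The specialization step is that of \cite[\S1]{CTP}, applied to families that are not proper, as in \cite{LS} and \cite{LZ}. The invariant is the symbol formed by the coordinates of a torus, as in \cite{S1} and \cite{S2}. We evaluate it only over henselian fields, so that neither a resolution nor an alteration of the special fibre is needed.

In \S\ref{sec2} we construct the special fibre. We start from quadratic forms which are coefficients of the square of a Laurent polynomial. They are far fewer than their variables. Yet, after a few linear conditions are imposed, they have a common zero only where the symbol is divisible by $2$. We tie many copies of this system together by a linear code. A zero must then involve many copies, and each of them contributes a factor $2$. Finally we perturb the equations by terms which matter only away from the boundary of the torus. The idea of such a perturbation is Schreieder's \cite{S1}; auxiliary equations which compute monomials are used in \cite{LZ} and \cite{LX}. The same system shows that the subvarieties of $X$ of dimension at least $r$ have degree divisible by a large power of $2$ (Theorem \ref{degrees}). The combinatorial input is given in Appendix \ref{app}.

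\medskip

Throughout, $n\ge r\ge1$, and $X\subset\PP^{n+r}_\C$ is a \emph{very general} intersection of $r$ quadrics. By this we mean that the coefficients of its equations are algebraically independent over $\Q$. We write $K_b(F)$ for the Milnor $K$-groups of a field $F$. We write
\[
k=\bigcup_{m\ge1}\C((\varepsilon^{1/m}))
\]
for the field of Puiseux series, which is algebraically closed. Valuations may have any rank and are written multiplicatively; for their general theory see \cite{EP}. For a vector $y$ over a valued field, $\|y\|$ is the largest absolute value of a coordinate.

\section{Zero-cycles, specialization and symbols}\label{sec1}

\begin{defi}
The \emph{torsion order} $\Tor(X)$ is the least integer $e\ge1$ for which there is an equality
\begin{equation}\label{diag}
e\Delta_X=X\times z+Z\quad\text{in } CH_n(X\times X),
\end{equation}
where $z$ is a zero-cycle and $Z$ is supported on $W\times X$ for a proper closed subset $W\subset X$.
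\end{defi}

Suppose that $X$ and \eqref{diag} are defined over a field $F$. The action of correspondences then shows that $e$ kills all classes of degree zero in $CH_0(X_{F'})$, for every field $F'$ containing $F$.

\begin{lem}\label{degenerate}
Let $F\subset\C$ be a finitely generated field containing the coefficients of $X$. Let $Q_1,\dots,Q_r$ be any quadratic forms in $n+r+1$ variables over $k$. There is an embedding $F\to k((\pi))$ which takes the equations of $X$ to forms over $k[[\pi]]$ with reductions $Q_1,\dots,Q_r$.
\end{lem}

\begin{proof}
Choose quadratic forms $G_i$ over $k$ whose coefficients are algebraically independent over the field generated by those of the $Q_i$. The coefficients of the forms $Q_i+\pi_0G_i$ are algebraically independent over $\Q$. Sending the coefficients of $X$ to them embeds a subfield of $F$ in $k((\pi_0))$. The latter field has infinite transcendence degree over $\Q$, so this extends to an embedding of $F$ in its algebraic closure. The image lies in $k((\pi))$, where $\pi^m=\pi_0$ for some $m$.
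\end{proof}

\begin{prop}\label{special}
Let $U\subset\A^{n+r}_k$ be a closed subscheme defined by $r$ polynomials of degree at most $2$. Let $L$ be a field containing $k$, and let $P\in U(L)$ be a point at which their Jacobian matrix has rank $r$. Then $\Tor(X)\cdot[P]=0$ in $CH_0(U_L)$.
\end{prop}

\begin{proof}
We follow \cite[\S1]{CTP}. Put $e=\Tor(X)$. Choose a point $x\in X(\C)$ in the hyperplane at infinity, and a finitely generated field $F$ over which $X$, $x$ and \eqref{diag} are defined. Apply Lemma \ref{degenerate} to the equations of $U$, homogenized in degree $2$, and extend scalars to $A=L[[\pi]]$. After removing the hyperplane at infinity we have an affine $A$-scheme $\mathcal U$. Its special fibre is $U_L$. Its generic fibre $\mathcal U_K$, where $K=L((\pi))$, is an open subset of $X_K$ not containing $x$.

By Hensel's lemma $P$ lifts to a section of $\mathcal U$, with generic point $P'$. We have $e([P']-[x])=0$ on $X_K$, hence $e[P']=0$ in $CH_0(\mathcal U_K)$. The schematic closure of $\mathcal U_K$ in $\mathcal U$ is flat over $A$ and contains the section, and its special fibre is closed in $U_L$. Fulton's specialization homomorphism does not require properness (\cite[\S20.3]{F}, \cite[\S2.3]{LS}). It gives a map $CH_0(\mathcal U_K)\to CH_0(U_L)$ which sends $[P']$ to $[P]$.
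\end{proof}

We give $k$ its $\varepsilon$-adic valuation, which is trivial on $\C$.

\begin{defi}
A valued field extension $M$ of $k$ is \emph{admissible} if its residue field is $\C$ and the group $\Gamma_M=|M^\times|/|k^\times|$ is finitely generated. We write $\Gamma_M$ additively, and $[x]\in\Gamma_M$ for the class of $x\in M^\times$. For $t=(t_1,\dots,t_b)\in(M^\times)^b$ we put
\[
\omega(t)=[t_1]\wedge\dots\wedge[t_b]\in\Lambda^b\Gamma_M .
\]
\end{defi}

Since $|k^\times|$ is divisible, $\Gamma_M$ has no torsion, and so it is free. Suppose that $M$ is admissible and henselian. Then so is every finite extension of $M$. So is $M((\pi))$, with the composite of the $\pi$-adic valuation and the valuation of $M$. In that field, an element with a pole in $\pi$ is larger in absolute value than every element of $M$.

\begin{ex}\label{Lb}
Let $\kappa_b=\C((\tau_1))\cdots((\tau_b))$, with its usual valuation of rank $b$, and let $L_b=\bigcup_m\kappa_b((\varepsilon^{1/m}))$. Compose the $\varepsilon$-adic valuation with that of $\kappa_b$. Then $L_b$ is admissible and henselian, and $[\tau_1],\dots,[\tau_b]$ is a basis of $\Gamma_{L_b}$.
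\end{ex}

\begin{lem}\label{symbols}
Let $M$ be admissible and let $D\ge1$ be an integer.

(i) The rule $\{t_1,\dots,t_b\}\mapsto\omega(t)$ defines a homomorphism $K_b(M)\to\Lambda^b\Gamma_M$.

(ii) If $M$ is henselian and $\omega(t)$ is divisible by $D$, then $\{t_1,\dots,t_b\}$ is zero in $K_b(M)/D$.
\end{lem}

\begin{proof}
For $x\ne0,1$, one of $x$, $1-x$ and $x/(1-x)$ has absolute value $1$. Hence $[x]\wedge[1-x]=0$, which gives (i).

If $M$ is henselian, the units of its valuation ring form a divisible group, because the residue field is $\C$. The group $k^\times$ is divisible too, so $M^\times/M^{\times D}=\Gamma_M/D$. Symbols therefore define a multilinear map $\Gamma_M^b\to K_b(M)/D$. It is alternating, since $\{x,x\}=\{x,-1\}$ and $-1$ is a $D$-th power. It thus factors through $\Lambda^b\Gamma_M$, which gives (ii).
\end{proof}

\begin{theo}\label{criterion}
Let $U\subset\A^{n+r}_k$ be defined by $r$ polynomials of degree at most $2$. Let $t=(t_1,\dots,t_b)$ be invertible functions on $U$, and let $D\ge1$. Assume:

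(i) There is $\gamma\in k^\times$ with the following property. If $M$ is admissible, $P\in U(M)$ and $\omega(t(P))$ is not divisible by $D$, then $\|P\|\le|\gamma|$.

(ii) There is a point $P_0\in U(L_b)$ with $t(P_0)=(\tau_1,\dots,\tau_b)$ at which the Jacobian matrix has rank $r$.

Then $D$ divides $\Tor(X)$.
\end{theo}

\begin{proof}
Put $L=L_b$. For a closed point $P$ of $U_L$ let
\[
\varphi(P)=N_{L(P)/L}\{t_1(P),\dots,t_b(P)\}\in K_b(L)/D,
\]
and extend $\varphi$ linearly to zero-cycles. We show that it factors through $CH_0(U_L)$.

Let $C$ be the normalization of a closed integral curve in $U_L$, let $\overline C$ be its smooth completion, and let $f\in L(C)^\times$. The reciprocity law \cite[Proposition 7.4.4]{GS} states that
\[
\sum_{x\in\overline C}N_{L(x)/L}\,\partial_x\{f,t_1,\dots,t_b\}=0\quad\text{in }K_b(L).
\]
At a point $x\in C$ the $t_i$ are units, and the residue is $\operatorname{ord}_x(f)\{t_1(x),\dots,t_b(x)\}$. By the projection formula, these terms add up to the value of $\varphi$ on the image of $\operatorname{div}_C(f)$ in $U_L$.

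Let $x\in\overline C\setminus C$. The completion $M\simeq L(x)((\pi))$ of $L(C)$ at $x$ is admissible and henselian, and the curve gives a point $P\in U(M)$. As the curve is closed in affine space, some coordinate of $P$ has a pole at $x$. So $\|P\|>|\gamma|$, and $\omega(t(P))$ is divisible by $D$ by (i). By Lemma \ref{symbols}(ii), the symbol $\{t_1,\dots,t_b\}$ vanishes in $K_b(M)/D$. The term at $x$ is therefore zero modulo $D$. This proves that $\varphi$ respects rational equivalence.

By (ii) and Lemma \ref{symbols}(i), the element $\varphi(P_0)$ maps to a generator of $\Lambda^b\Gamma_L/D\simeq\Z/D$. By Proposition \ref{special} it is killed by $\Tor(X)$.
\end{proof}

\section{Systems of quadrics and torsion orders}\label{sec2}

\subsection{Quadratic forms attached to a set of lattice points}

\begin{defi}\label{config}
A \emph{configuration} consists of the following data.

(i) A nonempty finite set $V\subset\Z^s$.

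(ii) For each class $c\in\Z^s/2\Z^s$ which meets $V$, a vector $v_c\in c$ such that $(v-v_c)/2\in\N^s$ for all $v\in V\cap c$.

(iii) A finite set $\mathcal M\subset\N^s\setminus\{0\}$ which contains the standard basis vectors and all the nonzero vectors $(v-v_c)/2$ of (ii). Each element of $\mathcal M$ other than a basis vector must be the sum of an element of $\mathcal M$ and a basis vector.
\end{defi}

We put
\[
\Sigma=\{v+v' : v,v'\in V,\ v\ne v',\ v\equiv v'\bmod 2\}.
\]
Let $w$ be the number of classes which meet $V$, and put $a=\#V$, $\lambda=\#\Sigma$ and $\mu=\#\mathcal M$. Fix an integer $h\ge1$ bounding the $\ell^1$-norms of the $v\in V$ and of the $v_c$, and an integer $p$ with $2^p>2h$.

For variables $y=(y_v)_{v\in V}$ and $t=(t_1,\dots,t_s)$, define
\[
q_z(y)=\sum_{v+v'=z}y_vy_{v'}\quad(z\in\Sigma),\qquad
\ell_c(t;y)=\sum_{v\in V\cap c}t^{(v-v_c)/2}\,y_v .
\]
The first sum is over ordered pairs in $V\times V$. Thus $q_z$ is the coefficient of $x^z$ in $(\sum y_vx^v)^2$, and it does not involve $t$. We write $q$ for the vector of these $\lambda$ quadratic forms and $\ell$ for the vector of these $w$ linear forms.

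\begin{lem}\label{oneblock}
Let $M$ be admissible. Let $t\in(M^\times)^s$ be such that $\omega(t)$ is not divisible by $2$, and let $T\in|M^\times|$ be an upper bound for all the $|t_i|^{\pm1}$. Every nonzero $y\in M^V$ satisfies
\[
\|q(y)\|\ge T^{-2h}\|y\|^2\qquad\text{or}\qquad\|\ell(t;y)\|\ge T^{-h}\|y\| .
\]
\end{lem}

\begin{proof}
Let $\rho$ be the maximum of $|t^vy_v^2|$ over $v\in V$, and let $S\subset V$ be the set where it is attained. Then $\rho\ge T^{-h}\|y\|^2$. For $v,v'\in S$ we have $[t^{v-v'}]\in2\Gamma_M$. By hypothesis the $[t_i]$ are linearly independent in $\Gamma_M/2$, so $v\equiv v'$ modulo $2$. Hence $S$ lies in a single class $c$.

Suppose that $S$ has one element. The square of the term of index $v$ in $\ell_c$ has absolute value $|t^vy_v^2|/|t^{v_c}|$. So one term is strictly larger than the others, and
\[
|\ell_c(t;y)|^2=\rho/|t^{v_c}|\ge T^{-2h}\|y\|^2 .
\]

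Otherwise let $v_1>v_2$ be the two largest elements of $S$ in the lexicographic order, and let $z=v_1+v_2\in\Sigma$. If $v+v'=z$, then $|y_vy_{v'}|^2\le\rho^2/|t^z|$, with equality exactly when $v$ and $v'$ lie in $S$. By the choice of $v_1$ and $v_2$, this happens only for $\{v,v'\}=\{v_1,v_2\}$. The term $2y_{v_1}y_{v_2}$ therefore dominates $q_z$, and
\[
|q_z(y)|^2=\rho^2/|t^z|\ge T^{-4h}\|y\|^4 .\qedhere
\]
\end{proof}

We now take $N$ copies of the variables. We write $t=(t^{(1)},\dots,t^{(N)})$, which has $b=Ns$ entries, and $y=(y^{(1)},\dots,y^{(N)})$. Let $1\le j\le N$. A subspace $E\subset(\C^V)^N$ has \emph{distance at least $j$} if each of its nonzero vectors has at least $j$ nonzero components $y^{(i)}$. This means that $E$ meets trivially finitely many given subspaces of dimension $(j-1)a$. So it holds for a general $E$ of any dimension up to $(N-j+1)a$.

\begin{lem}\label{manyblocks}
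Let $E$ have distance at least $j$, and let $M$ be admissible. Let $t\in(M^\times)^b$ be such that $\omega(t)$ is not divisible by $2^j$, and let $T$ be the largest absolute value of an entry of $t$ or of its inverse. For every nonzero $y\in E\otimes_\C M$ there is an index $i$ such that
\[
\|q(y^{(i)})\|\ge T^{-2h}\|y\|^2\qquad\text{or}\qquad\|\ell(t^{(i)};y^{(i)})\|\ge T^{-h}\|y\| .
\]
\end{lem}

\begin{proof}
Let $I$ be the set of $i$ for which $\omega(t^{(i)})$ is divisible by $2$. Since $\omega(t)$ is the exterior product of the $\omega(t^{(i)})$, the set $I$ has at most $j-1$ elements. The projection of $E$ to the components outside $I$ is therefore injective, and has a left inverse with complex coefficients. As the valuation is trivial on $\C$, we get $\|y^{(i)}\|=\|y\|$ for some $i\notin I$. Apply Lemma \ref{oneblock} to this component.
\end{proof}

\subsection{The special fibre}

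\begin{prop}\label{construction}
Let a configuration and integers $1\le j\le N$ be given. Suppose that
\begin{align}
N(w+\lambda+\mu)+p+1&\le r,\label{cond1}\\
n+N(w+\lambda-s)+1&\le(N-j+1)a.\label{cond2}
\end{align}
Then $2^j$ divides $\Tor(X)$.
\end{prop}

\begin{proof}
We construct a scheme $U$ satisfying the hypotheses of Theorem \ref{criterion} with $b=Ns$ and $D=2^j$.

\smallskip
\emph{Linear data.} Put $R=N(w+\lambda)$ and $\delta=n-b+R$. Since $\mu\ge s$, we have $n\ge r\ge b$, and so $\delta\ge R$. Group $\tau=(\tau_1,\dots,\tau_b)$ into $N$ blocks $\tau^{(i)}$. Choose general vectors $\xi_0,\dots,\xi_\delta\in(\C^V)^N$, and for $u=(u_1,\dots,u_\delta)$ put
\[
y=\xi_0+u_1\xi_1+\dots+u_\delta\xi_\delta .
\]
By \eqref{cond2}, these vectors are a basis of a subspace $E$ of distance at least $j$.

The $Nw$ linear forms $\ell_c(\tau^{(i)};y^{(i)})$ on $(\kappa_b^V)^N$ are nonzero and involve disjoint sets of variables. Since $\delta\ge Nw$ and the $\xi_l$ are general, their differentials with respect to $u$ are linearly independent over $\kappa_b$. Since $\delta\ge R$, we can complete them to an independent family of $R$ forms by adding some of the $du_l$. Hence there are linear forms $A_{i,z}(u)$ with complex coefficients such that the $R$ functions
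\begin{equation}\label{indep}
\ell_c(\tau^{(i)};y^{(i)}),\qquad q_z(y^{(i)})-A_{i,z}(u)
\end{equation}
have independent differentials at $u=0$.

\smallskip
\emph{Equations.} For each $i\le N$ take one coordinate for each monomial in $t^{(i)}$ with exponent in $\mathcal M$, and one for the inverse of each entry of $t^{(i)}$. By Definition \ref{config}(iii), each of these, apart from the entries of $t^{(i)}$ themselves, is determined by one equation of degree $2$. This gives $N\mu$ equations in $N\mu+b$ coordinates, which define the torus $\mathbb G_m^b$.

Let $\sigma_0$ be the sum of all the entries of $t$ and of their inverses. It is a linear form in these coordinates. Add coordinates $\sigma_1,\dots,\sigma_p,\eta$ and the $p+1$ equations
\[
\sigma_l=\sigma_{l-1}^2\quad(1\le l\le p),\qquad\eta\,(1+\varepsilon\sigma_p)=1 .
\]
Finally add the coordinates $u$ and the $R$ equations
\begin{equation}\label{eqs}
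\begin{aligned}
\ell_c(t^{(i)};y^{(i)})&=\eta\,\ell_c(t^{(i)};\xi_0^{(i)}),\\
q_z(y^{(i)})&=\eta\,\bigl(q_z(\xi_0^{(i)})+A_{i,z}(u)\bigr).
\end{aligned}
\end{equation}
These have degree at most $2$, because each monomial in $t$ which occurs in $\ell_c$ is either $1$ or a coordinate.

We now have $r_0=N(w+\lambda+\mu)+p+1$ equations in $n+r_0$ coordinates. By \eqref{cond1} we may add $r-r_0$ further coordinates, and equations setting them to zero. This defines $U\subset\A^{n+r}_k$.

\smallskip
\emph{Hypothesis (i).} Consider a point of $U(M)$, with $M$ admissible, at which $\omega(t)$ is not divisible by $2^j$. In particular $\omega(t)\neq0$, so the classes in $\Gamma_M$ of the entries of $t$ are linearly independent. The $2b$ summands of $\sigma_0$ thus have distinct absolute values, none of which lies in $|k^\times|$. Let $T>1$ be the largest. Then $|\sigma_0|=T$ and $|\varepsilon\sigma_p|\ne1$, so
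\[
|\eta|^{-1}=\max\bigl(1,\ |\varepsilon|\,T^{2^p}\bigr).
\]
The $\xi_l$ are independent complex vectors, so $\|y\|=\max(1,\|u\|)$. The equations \eqref{eqs} then give, for every $i$,
\[
\|q(y^{(i)})\|\le|\eta|\,\|y\|,\qquad\|\ell(t^{(i)};y^{(i)})\|\le|\eta|\,T^h .
\]
Either alternative of Lemma \ref{manyblocks} yields $\|y\|\le|\eta|\,T^{2h}$. As $2^p>2h$, we obtain
\[
1\le\|y\|\le|\varepsilon|^{-1}T^{-1}.
\]
Hence $T$ and $\|u\|$ are at most $|\varepsilon|^{-1}$, and $|\eta|\le1$. The remaining coordinates are fixed Laurent polynomials in $t$ with complex coefficients, so they are bounded by a fixed power of $|\varepsilon|^{-1}$.

\smallskip
\emph{Hypothesis (ii).} Set $t=\tau$. This determines all the coordinates other than $u$. They lie in $\kappa_b[[\varepsilon]]$, and $\eta\equiv1$ modulo $\varepsilon$. Modulo $\varepsilon$, the equations \eqref{eqs} have the solution $u=0$, and by \eqref{indep} their Jacobian matrix with respect to $u$ has rank $R$ there. Hensel's lemma gives a solution over $\kappa_b[[\varepsilon]]\subset L_b$ at which this matrix still has rank $R$. The other $r-R$ equations do not involve $u$. Their Jacobian matrix with respect to the coordinates other than $t$ and $u$ is triangular and invertible. The full Jacobian matrix therefore has rank $r$.
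\end{proof}

\begin{theo}\label{main}
Let $X\subset\PP^{n+r}_\C$ be a very general intersection of $r$ quadrics, with $n\ge r$. Then $\Tor(X)$ is divisible by $2^j$ in each of the following cases:

(i) $j=\lfloor 2^{-42}\,r^9/n^8\rfloor$;

(ii) $j\ge 1$ and $4n+240j\le5r$.

\noindent In particular, for every $C\ge1$ there is $c>0$ such that $2^{cr}\le\Tor(X)\le2^r$ whenever $r$ is large and $r\le n\le Cr$.
\end{theo}

\begin{proof}
(i) Choose $m$ with $16n/r\le2^m<32n/r$. Then $m\ge4$. Put
\[
x=r/2^{8m+1},\qquad N=\lfloor x\rfloor-1,\qquad j'=\lfloor x/2\rfloor .
\]
We have $j'\ge j$. We may assume $j'\ge1$, and then $N\ge2j'-1\ge j'$. Take the configuration of Proposition \ref{large}. Both $w+\lambda+\mu$ and $p+1$ are at most $2^{8m+1}$, so \eqref{cond1} holds. Moreover $N-j'+1\ge\lfloor x\rfloor/2>x/4$, so
\begin{equation}\label{room}
(N-j'+1)a>2^{9m}x/4=2^mr/8\ge2n\ge n+r .
\end{equation}
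Since $N(w+\lambda)\le r$, this implies \eqref{cond2} for $j'$. Apply Proposition \ref{construction}.

(ii) Take the configuration of Proposition \ref{small}. Conditions \eqref{cond1} and \eqref{cond2} read $32N+4\le r$ and $n\le40N-60j+59$. Let $N=\lfloor(r-4)/32\rfloor$, so that $N\ge(r-35)/32$. The first condition holds. So does the second, because
\[
40N-60j+59\ge5r/4-60j\ge n .
\]
Finally $n\ge r$ gives $r\ge240j$, whence $N\ge j$.
\end{proof}

\begin{rema}
The same lower bounds hold for a very general Fano complete intersection of dimension $n$ and of any multidegree $(d_1,\dots,d_r)$ with all $d_i\ge2$. In Lemma \ref{degenerate} and Proposition \ref{special} one homogenizes the $i$-th equation in degree $d_i$, and nothing else changes.
\end{rema}

\subsection{Degrees of subvarieties}

\begin{theo}\label{degrees}
Let $X$ be as in Theorem \ref{main} and let $j=\lfloor2^{-42}\,r^9/n^8\rfloor$. Every subvariety $Z\subset X$ of dimension at least $r$ has degree divisible by $2^j$.
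\end{theo}

\begin{proof}
We may assume $j\ge1$, and we keep the notation of the proof of Theorem \ref{main}(i). By \eqref{room} there is a subspace $E$ of dimension $n+r+1$ and distance at least $j$. Let $X_0$ be the subscheme of the projective space of lines in $E\otimes_\C k$ defined by the $N\lambda\le r$ forms $q_z(y^{(i)})$. Complete these by zero forms to a list of $r$ forms, and apply Lemma \ref{degenerate} to a field of definition of $X$ and $Z$. Then $Z$ specializes to a cycle on $X_0$ of the same dimension and degree.

Over $L=L_b$, intersect this cycle with the $Nw\le r$ sections $\ell_c(\tau^{(i)};y^{(i)})$ of $\mathcal O(1)$, in the sense of \cite[\S2.3]{F}, and then with further hyperplanes. We obtain a zero-cycle of degree $\deg Z$, supported on the locus in $X_{0,L}$ where all these sections vanish. Let $M$ be the residue field of a closed point of that locus. By Lemma \ref{manyblocks}, $\omega(\tau)$ is divisible by $2^j$ in $\Lambda^b\Gamma_M\simeq\Z$. In other words, $2^j$ divides the index $[\Gamma_M:\Gamma_L]$. This index equals $[M:L]$, because $L$ is henselian with residue field $\C$. So $2^j$ divides $\deg Z$.
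\end{proof}

\appendix
\section{Two configurations}\label{app}

\begin{prop}\label{small}
There is a configuration with
\[
s=6,\quad a=60,\quad w=20,\quad\lambda=\mu=6,\quad h=p=3 .
\]
\end{prop}

\begin{proof}
Let $e_1,\dots,e_6$ be the standard basis. Each of the $20$ subsets $J\subset\{1,\dots,6\}$ with three elements gives a vector $v_J=-\sum_{i\in J}e_i$, and these are distinct modulo $2$. Let $V$ consist of the vectors $v_J+2e_i$ with $i\in J$, and take the $v_J$ as the vectors $v_c$. For $\mathcal M$ take the standard basis. If $J=\{i,i',i''\}$, then
\[
(v_J+2e_i)+(v_J+2e_{i'})=-2e_{i''} .
\]
Hence $\Sigma=\{-2e_1,\dots,-2e_6\}$.
\end{proof}

\begin{prop}\label{large}
For every $m\ge4$ there is a configuration with
\[
a=2^{9m},\quad w=2^{8m},\quad\lambda\le2^{8m-1},\quad\mu\le2^{8m-1},\quad h=8m,\quad p=m+4 .
\]
\end{prop}

\begin{proof}
We first choose a binary code by Gilbert's greedy argument. A Hamming ball of radius $2m$ in $\{\pm1\}^{8m}$ has
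\[
\sum_{i\le2m}\binom{8m}{i}\le3^{2m}\Bigl(1+\frac13\Bigr)^{8m}=\Bigl(\frac{256}{27}\Bigr)^{2m}<2^{7m}
\]
elements, so $2^m$ such balls do not cover the cube. Starting from $(1,\dots,1)$, we can therefore choose $2^m$ further words, one at a time, so that all mutual distances are at least $2m$. Let $\mathcal C$ be the set of these $2^m$ words. Two distinct words of $\mathcal C$ agree in at most $6m$ places, and each word has at most $6m$ entries equal to $1$.

Let $s=16m$, and index the basis of $\Z^s$ as $e_{i,0},e_{i,1}$ for $1\le i\le8m$. Let $V$ consist of the vectors
\[
v(g,\beta)=\sum_{i=1}^{8m}\beta_i\,e_{i,g_i},\qquad g\in\{0,1\}^{8m},\quad\beta\in\mathcal C .
\]
There are $2^{9m}$ of them. Two are congruent modulo $2$ exactly when they have the same $g$, so $w=2^{8m}$. For the class $c$ given by $g$ take $v_c=-\sum_ie_{i,g_i}$. All these vectors have $\ell^1$-norm $8m$, and $2^{m+4}>16m$.

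For $\beta\ne\beta'$, the sum $v(g,\beta)+v(g,\beta')$ depends only on the pair $\{\beta,\beta'\}$ and on the $g_i$ at the places where $\beta$ and $\beta'$ agree. Hence
\[
\lambda\le\binom{2^m}{2}\,2^{6m}\le2^{8m-1}.
\]

Finally, $(v(g,\beta)-v_c)/2=\sum_{\beta_i=1}e_{i,g_i}$. Order each such sum by increasing $i$. Let $\mathcal M$ consist of the basis vectors and of all the nonempty initial partial sums. For a given $\beta$ there are at most $2^l$ partial sums with $l$ terms, and $l\le6m$. Thus
\[
\mu\le16m+2^m\cdot2^{6m+1}\le2^{8m-1}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem{CL} A. Chatzistamatiou and M. Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3 : non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

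\bibitem{EP} A. J. Engler and A. Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{F} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem{HPT} B. Hassett, A. Pirutka and Yu. Tschinkel, \emph{Intersections of three quadrics in $\PP^7$}, Surveys in Differential Geometry \textbf{22}, International Press, 2018, 259--274.

\bibitem{H} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem{LS} J. Lange and S. Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, Forum Math. Pi \textbf{13} (2025), e25.

\bibitem{LZ} J. Lange and G. Zhang, \emph{Torsion order and irrationality of complete intersections}, arXiv:2510.24258.

\bibitem{LX} J. Liang and S. Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

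\bibitem{NO} J. Nicaise and J. C. Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. \textbf{171} (2022), 3023--3075.

\bibitem{S1} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem{S2} S. Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem{V} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
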